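\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\ep\varepsilon
\newcommand\ph\varphi
\newcommand\one{\mathbf 1}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cQ{\mathcal Q}
\newcommand\fG{\mathfrak G}
\DeclareMathOperator\sdp{sdp}
\DeclareMathOperator\im{im}
\newcommand{\eop}{\hfill$\Box$}

\title[Refutations of formulas and linear matrix inequalities]
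{Sums of squares refutations of Boolean formulas\\ are as hard as linear matrix inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A sums of squares refutation of bounded degree of a Boolean formula is a solution of a linear matrix
inequality of a very special kind. We show that these inequalities are as hard as general ones.
Every rational linear matrix inequality can be transformed in polynomial time into a $3$-CNF in $n$ variables which has a refutation of degree $3$ if the inequality is infeasible, and no refutation of degree at most $n^{1/5}$ otherwise.
Hence the Lasserre relaxation of $3$-SAT of any fixed degree at least $3$ is polynomial time equivalent to exact semidefinite feasibility.
So is comparing the Lov\'asz number or the Goemans--Williamson bound of a graph with an integer.
We also construct $6$-CNFs with refutations of degree $6$ all of whose refutations, of whatever degree, take $2^{\Omega(n^{1/5})}$ bits.
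Thus, unconditionally, sums of squares is not degree automatable as a proof system for CNFs.
The proofs use bijections between sets whose cardinalities are real numbers.
\end{abstract}

\maketitle

\noindent
Given rational symmetric matrices $A_0,\dots,A_\nu$, the \emph{feasibility problem for linear matrix inequalities} (LMIs) asks whether
\[
A_0+x_1A_1+\dots+x_\nu A_\nu\succeq0
\]
has a solution $x\in\R^\nu$. Its complexity in the bit model is a long-standing open problem.
Ramana \cite{ra}, and later Klep and Schweighofer \cite{ks} by means of sums of squares, showed that it reduces to its own complement.
It was recently placed in the counting hierarchy \cite{me,oa}. It contains the comparison of sums of square roots, and by Tarasov and Vyalyi \cite{tv} it is at least as hard as PosSLP, the problem of deciding whether an integer given by an arithmetic circuit is positive \cite{abkm}.
None of these problems is known to lie in NP.

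The LMIs of combinatorial optimization have a better reputation. The most important ones come from the sums of squares hierarchy \cite{gv,la,pa}. In particular, whether a formula in conjunctive normal form (CNF) with $n$ variables has a sums of squares refutation of degree $d$ is an LMI feasibility problem of size $n^{O(d)}$.
It has often been asserted that such a refutation can therefore be found in time $n^{O(d)}$, a property called \emph{degree automatability}.

O'Donnell \cite{od} pointed out that this does not follow, since the coefficients might be too large, and asked what happens for Boolean variables.
Raghavendra and Weitz \cite{rw} found an inequality over a system of Boolean quadratic equations whose low degree proofs need exponentially many bits. Hakoniemi \cite{ha} obtained such a bound for refutations of arbitrary degree.
Sufficient conditions for small coefficients are given in \cite{rw,gps,bmv}.
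To our knowledge, two questions have remained open. First, the examples of \cite{rw,ha} consist of knapsack-like equations in many variables. They say nothing about clauses, which are the inputs in propositional proof complexity and in constraint satisfaction.
Second, large coefficients do not prevent us from \emph{deciding} quickly whether a refutation exists, or from approximating the value of a relaxation.

In this article we answer the first question, and we show that the second is equivalent to the general LMI feasibility problem.
\begin{enumerate}[(1)]
\item Distinguishing $3$-CNFs with a refutation of degree $3$ from those with no refutation of degree at most $n^{1/5}$ is as hard as LMI feasibility (Theorem~\ref{thm:main} and Corollary~\ref{cor:equiv}). The same goes for approximating the value of a Boolean Lasserre relaxation (Corollary~\ref{cor:value}), and for comparing the Lov\'asz number or the Goemans--Williamson bound of a simple unweighted graph with an integer (Theorem~\ref{thm:graphs}).
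\item There are $6$-CNFs with refutations of degree $6$ such that every refutation has exponentially many terms or a doubly exponential coefficient (Theorem~\ref{thm:bits}).
\end{enumerate}
We do not determine the complexity of LMI feasibility itself.

Both results come from one construction. We write an LMI as a system of quadratic equations with nonnegative integer coefficients and read the unknowns as cardinalities of sets. Sums become disjoint unions, products become Cartesian products, and each equation becomes the existence of a bijection, which can be said with clauses.
A refutation of degree $3$ can count, and so it recovers the equations. On the other hand, we prove that even a refutation of high degree cannot tell that cardinalities are integers.

Fractional cardinalities go back to Grigoriev's lower bound for the knapsack problem \cite{gr}, on which \cite{rw,ha} rest. Potechin \cite{po} developed them into a method for symmetric problems, and Kraj\'\i\v cek \cite{kr} used abstract cardinalities for algebraic proofs over finite fields.
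The formal sums that we use are those underlying Deligne's category of representations of $S_t$ \cite{de}, in the form of Harman and Snowden \cite{hs}.
What we add is the encoding of arbitrary real quadratic systems by clauses, and a proof of positivity for many interdependent bijections that tolerates small errors.

Section~\ref{sec:not} contains the notation. In Section~\ref{sec:formula} we construct the formulas and their refutations of degree $3$. Section~\ref{sec:real} proves the degree lower bound. The equivalence with LMI feasibility is derived in Section~\ref{sec:complexity}, and the bound on the bit size in Section~\ref{sec:size}.

\section{Notation and terminology}\label{sec:not}

We put $[N]:=\{1,\dots,N\}$ and $(x)_j:=x(x-1)\dotsm(x-j+1)$. The truth value of a statement is denoted by $\one[\,\cdot\,]\in\{0,1\}$. All reductions are polynomial time many-one reductions in the bit model.

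\subsection{Linear pencils and quadratic systems}

A \emph{linear pencil} is an expression $L(x)=A_0+\sum_{i=1}^\nu x_iA_i$ with symmetric $m\times m$ matrices $A_i$. It is \emph{feasible} if $L(x)\succeq0$ for some $x\in\R^\nu$. After clearing denominators, all our pencils have integer entries. We use two known facts.
\begin{enumerate}
\item[(F1)] From $L$ one can compute in polynomial time a pencil which is feasible if and only if $L$ is infeasible \cite{ra}, \cite[Theorem 3.5.2]{ks}.
\item[(F2)] There is an absolute constant $c\in\N$ such that each feasible pencil of bit size $s\ge2$ has a solution with $|x_i|\le2^{2^k}$ for all $i$, where $k=s^c$ \cite{pk}.
\end{enumerate}

A \emph{pseudo-solution} of a system of equations $f=0$ of degree at most $2$ is a linear form $\lambda$ on the real polynomials of degree at most $2$ such that $\lambda(1)=1$, $\lambda(q^2)\ge0$ whenever $\deg q\le1$, and $\lambda(f)=0$ for each equation. Its existence is not affected by an invertible affine change of variables.

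\subsection{Formulas and refutations}

A \emph{literal} in the variables $X_1,\dots,X_n$ is one of the polynomials $X_i$ and $1-X_i$. A \emph{term} is a real multiple of a product of literals.
A \emph{clause} is a product of literals, and it is \emph{satisfied} by the points of $\{0,1\}^n$ at which it vanishes. For instance, $X_1\vee\neg X_2$ is written $(1-X_1)X_2$. A \emph{$k$-CNF} is a finite set of clauses with at most $k$ factors each.

We write $f\equiv f'$ if the polynomials $f$ and $f'$ agree on $\{0,1\}^n$.

\begin{definition}
A \emph{refutation} of a CNF $\Phi$ is a congruence
\begin{equation}\label{eq:ref}
-1\equiv\sum_jq_j^2+\sum_{f\in\Phi}h_ff
\end{equation}
with real polynomials $q_j$ and $h_f$. It is \emph{of degree $d$} if all $q_j^2$ and all $h_ff$ have degree at most $d$.
\end{definition}

For a polynomial $q$ of degree at most $d$, let $\|q\|_d$ be the least sum of the absolute values of the coefficients when $q$ is written, up to $\equiv$, as a sum of terms with at most $d$ literals each.

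\subsection{One-in-three systems}

A \emph{one-in-three system} is a finite set of equations $\ell_1+\ell_2+\ell_3=1$. Here the $\ell_j$ are literals of distinct variables, except that one of them may be the constant $0$.
The \emph{clauses} of such an equation are the nonzero polynomials among
\[
(1-\ell_1)(1-\ell_2)(1-\ell_3),\qquad\ell_1\ell_2,\qquad\ell_1\ell_3,\qquad\ell_2\ell_3.
\]
We identify the equation with the polynomial $e:=\ell_1+\ell_2+\ell_3-1$. Expanding gives
\begin{align}
e^2&\equiv(1-\ell_1)(1-\ell_2)(1-\ell_3)+(1+\ell_3)\ell_1\ell_2+\ell_1\ell_3+\ell_2\ell_3,\label{eq:esq}\\
2\ell_1\ell_2&\equiv(\ell_1+\ell_2-\ell_3)\,e.\label{eq:orth}
\end{align}
A \emph{vector solution} of the system is a linear map $v$ from the polynomials of degree at most $1$ to a Euclidean space such that $\|v(1)\|=1$, $\langle v(X_i),v(1-X_i)\rangle=0$ for all $i$, and $v(e)=0$ for all equations $e$.

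\section{From pencils to formulas}\label{sec:formula}

In this section we associate a $3$-CNF to each pencil, and we refute it in degree $3$ when the pencil is infeasible.

\subsection{Counting systems}

\begin{definition}
Let $\Lambda:=\{Y_1,1-Y_1,\dots,Y_\kappa,1-Y_\kappa\}$, where the $Y_i$ are real unknowns. A \emph{counting system} $\cQ$ is a finite family of equations
\begin{equation}\label{eq:count}
\sum_{\mu\in T_g}\alpha_\mu\beta_\mu=c_g,
\end{equation}
indexed by $g$. The $T_g$ are disjoint finite sets, $\alpha_\mu,\beta_\mu\in\Lambda$, and the $c_g$ are integers with $1\le c_g\le|T_g|$.
\end{definition}

\begin{lemma}\label{lem:convert}
Let $f$ be a nonconstant polynomial in $W_1,\dots,W_\kappa$, given as a sum of $j$ monomials of degree at most $2$ with coefficients $\pm1$, repetitions allowed. The substitution $W_i=4Y_i-2$ turns $f=0$ into an equation \eqref{eq:count} with $|T_g|\le48j$. It identifies $[-1,1]^\kappa$ with $[\frac14,\frac34]^\kappa$.
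\end{lemma}

\begin{proof}
Write each monomial as a product of two factors from $1,W_1,\dots,W_\kappa$. Substitute $1=Y_1+(1-Y_1)$ and $W_i=Y_i+Y_i-(1-Y_i)-(1-Y_i)$, and expand without cancelling. This gives at most $16j$ products $\pm\alpha\beta$ with $\alpha,\beta\in\Lambda$, at least one of them with a minus sign. Replace each of those with a minus sign according to
\[
-\alpha\beta=\alpha(1-\beta)+(1-\alpha)\beta+(1-\alpha)(1-\beta)-1.\qedhere
\]
\end{proof}

We will twice use Khachiyan's well-known device of repeated squaring,
\begin{equation}\label{eq:chain}
2W_0=1,\qquad W_{j+1}=W_j^2\quad(0\le j<k).
\end{equation}
Its only solution is $W_j=2^{-2^j}$. Each pseudo-solution has $\lambda(W_k)>0$, because $\lambda(W_{j+1})=\lambda(W_j^2)\ge\lambda(W_j)^2$.

\begin{lemma}\label{lem:pencil}
From a pencil $L$ one can compute in polynomial time a counting system $\cQ$ with the following properties.
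\begin{enumerate}[\rm(a)]
\item If $L$ is feasible, then $\cQ$ has a solution in $[\frac14,\frac34]^\kappa$.
\item If $\cQ$ has a pseudo-solution, then $L$ is feasible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be as in (F2). Let $b\ge1$ be minimal such that the absolute values of all entries of all $A_i$ add up to less than $2^b$. By binary expansion, $2^{-b}A_i=\sum_{j=1}^b2^{-j}A_{ij}$ with symmetric matrices $A_{ij}$ over $\{-1,0,1\}$. Take unknowns $H_{ij}$ for $0\le i\le\nu$ and $0\le j\le b$, and an $m\times m$ matrix $F$ of unknowns. Consider \eqref{eq:chain} together with
\[
H_{00}=W_k,\qquad2H_{i,j+1}=H_{ij}\quad(0\le j<b),\qquad\sum_{i=0}^\nu\sum_{j=1}^bH_{ij}A_{ij}=FF^{\mathsf T}.
\]
Let $\cQ$ arise from this system by Lemma~\ref{lem:convert}.

Suppose $L(x)\succeq0$ and $|x_i|\le2^{2^k}$. Put $x_0:=1$, $W_j:=2^{-2^j}$ and $H_{ij}:=2^{-j}W_kx_i\in[-1,1]$. The double sum equals $2^{-b}W_kL(x)$, which is positive semidefinite with diagonal entries at most $1$. It is therefore of the form $FF^{\mathsf T}$ with all entries of $F$ in $[-1,1]$. This proves (a).

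If $\lambda$ is a pseudo-solution, then $\sum_i\lambda(H_{i0})A_i=2^b\lambda(FF^{\mathsf T})\succeq0$, where $\lambda$ is applied entrywise. Dividing by $\lambda(H_{00})=\lambda(W_k)>0$ proves (b).
\end{proof}

\subsection{The formula associated to a counting system}\label{subs:formula}

Fix a counting system $\cQ$ and an integer $N\ge2$. We take Boolean variables $X_{i,p}$ for $i\in[\kappa]$ and $p\in[N]$. For $\alpha\in\Lambda$, let $\alpha[p]$ be $X_{i,p}$ if $\alpha=Y_i$, and $1-X_{i,p}$ if $\alpha=1-Y_i$.
Thus an assignment attaches a subset of $[N]$ to each $\alpha\in\Lambda$. The left hand side of \eqref{eq:count} then describes a disjoint union of products of such subsets. Our formula will say that this union is in bijection with a fixed set $U_g$ of $c_gN^2$ elements. We take the sets $U_g$ to be disjoint.

For each $g$ and each $w=(\mu,p,p')\in T_g\times[N]^2$, introduce variables $P_w,P_w',P_w'',P_w'''$ and the equations
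\begin{equation}\label{eq:and}
P_w+P_w'+(1-\ell)=1,\qquad P_w+P_w''+(1-\ell')=1,\qquad\ell+P_w''+P_w'''=1,
\end{equation}
where $\ell:=\alpha_\mu[p]$ and $\ell':=\beta_\mu[p']$. Their Boolean solutions are given by
\begin{equation}\label{eq:andsol}
P_w=\ell\ell',\quad P_w'=\ell(1-\ell'),\quad P_w''=(1-\ell)\ell',\quad P_w'''=(1-\ell)(1-\ell').
\end{equation}
The bijection is described by variables $Z_{w,u}$ for $u\in U_g$, subject to
\begin{align}
(1-P_w)+\sum_{u\in U_g}Z_{w,u}&=1&&(w\in T_g\times[N]^2),\label{eq:row}\\
\sum_{w\in T_g\times[N]^2}Z_{w,u}&=1&&(u\in U_g).\label{eq:col}
\end{align}
Each of the \emph{long equations} \eqref{eq:row} and \eqref{eq:col} has the form $\ell_1+\dots+\ell_k=1$ with $k\ge2$. We replace it by
\begin{equation}\label{eq:prefix}
S_{j-1}+\ell_j+(1-S_j)=1\qquad(j\in[k]),
\end{equation}
where $S_0:=0$, $S_k:=1$, and $S_1,\dots,S_{k-1}$ are new variables used for this long equation only. Adding up \eqref{eq:prefix} gives back the long equation.

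\begin{definition}
The one-in-three system $\cE(\cQ,N)$ consists of all equations \eqref{eq:and} and \eqref{eq:prefix}. The $3$-CNF $\Phi(\cQ,N)$ consists of their clauses.
\end{definition}

The numbers of variables, equations and clauses are all
\begin{equation}\label{eq:size}
O\Big(\kappa N+N^4\sum_g|T_g|^2\Big).
\end{equation}

\subsection{Refutations of degree three}

\begin{lemma}\label{lem:vector}
If $\cE(\cQ,N)$ has a vector solution, then $\cQ$ has a pseudo-solution.
\end{lemma}

\begin{proof}
A vector solution $v$ defines a linear form $\lambda$ on the polynomials of degree at most $2$ by $\lambda(ff')=\langle v(f),v(f')\rangle$ for $\deg f,\deg f'\le1$. This form is nonnegative on squares, respects $\equiv$, and satisfies $\lambda(1)=1$. Moreover $\lambda(fe)=0$ for all equations $e$ and $\deg f\le1$. By \eqref{eq:orth}, it vanishes on the product of any two literals of one equation.
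The second, third and first equation of \eqref{eq:and} now give, in this order,
\[
\lambda(\ell\ell')=\lambda(\ell P_w)+\lambda(\ell P_w'')=\lambda(\ell P_w)=\lambda(P_w).
\]
Together with \eqref{eq:row} and \eqref{eq:col}, this shows for each $g$ that
\[
\sum_{\mu\in T_g}\sum_{p,p'\in[N]}\lambda\big(\alpha_\mu[p]\beta_\mu[p']\big)=\sum_w\lambda(P_w)=\sum_{w,u}\lambda(Z_{w,u})=c_gN^2.
\]
So substituting $\frac1N\sum_pX_{i,p}$ for $Y_i$ and then applying $\lambda$ yields a pseudo-solution of $\cQ$.
\end{proof}

The next lemma is an instance of standard semidefinite duality.

\begin{lemma}\label{lem:three}
If a one-in-three system has no vector solution, then its clauses have a refutation of degree $3$.
\end{lemma}

\begin{proof}
Let $V$ be the space of functions on $\{0,1\}^n$ of degree at most $2$, and let $\Sigma\subseteq V$ be the cone of sums of squares of affine functions. Put $s_0:=1$ and $s_i:=1-2X_i$. Then $1$ and the $s_is_j$ with $0\le i<j\le n$ form a basis of $V$, and $1\pm s_is_j\equiv\frac12(s_i\pm s_j)^2$. Hence $1$ is an interior point of $\Sigma$.

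Let $z$ be the sum of the squares $e^2$ of all equations. Suppose that $-1\notin\Sigma+\R z$. Then some nonzero linear form $\lambda$ on $V$ is nonnegative on this convex cone. It is positive at the interior point $1$, so we may assume $\lambda(1)=1$. From $\lambda(z)=0$ we get $\lambda(e^2)=0$ for all $e$. A Gram representation $\lambda(ff')=\langle v(f),v(f')\rangle$ is then a vector solution, contrary to the hypothesis.
Thus $-1\in\Sigma+\R z$, and \eqref{eq:esq} turns this into a refutation of degree $3$.
\end{proof}

\section{Sets of real cardinality}\label{sec:real}

If $\Phi(\cQ,N)$ is satisfiable, then $\cQ$ has a rational solution with denominator $N$. We show here that a real solution already excludes refutations of degree $N/48$. For use in Section~\ref{sec:size}, we allow the solution to be inexact.

\subsection{Configurations}\label{subs:conf}

Throughout this section, fix a counting system $\cQ$ and $d\in\N$, and put
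\[
r:=3d,\qquad N:=16r=48d,\qquad\Phi:=\Phi(\cQ,N).
\]
Let $n$ be the number of variables of $\Phi$. Our aim is the following.

\begin{proposition}\label{prop:E}
Let $y\in[\frac14,\frac34]^\kappa$ and $0\le\ep\le\frac12$ satisfy
\[
N^2\,\Big|\sum_{\mu\in T_g}\alpha_\mu(y)\beta_\mu(y)-c_g\Big|\le\ep\qquad\text{for all }g.
\]
Then there is a linear form $E$ on the real functions on $\{0,1\}^n$ such that $E(1)=1$ and
\begin{align}
|E(hf)|&\le\ep(n+1)^{d}\,\|h\|_d,\label{eq:Eclause}\\
E(q^2)&\ge-\ep(n+1)^{17d}\,\|q\|_d^2\label{eq:Epos}
\end{align}
for all $f\in\Phi$ and all polynomials $h,q$ of degree at most $d$.
\end{proposition}

For each $\alpha\in\Lambda$, take an infinite set $\Omega_\alpha:=\{\alpha\}\times\N$ of \emph{atoms}. Let $\fG$ be the group of all permutations of the atoms that preserve each $\Omega_\alpha$. The words \emph{invariant} and \emph{equivariant} refer to $\fG$.

Let $\Gamma$ be the disjoint union of $[\kappa]$ and the set of indices $g$. To each $\gamma\in\Gamma$ we attach a finite set $U_\gamma$ of \emph{slots} and an infinite set $O_\gamma$ of \emph{objects}. For $i\in[\kappa]$ they are
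\[
U_i:=\{i\}\times[N],\qquad O_i:=\Omega_{Y_i}\cup\Omega_{1-Y_i}.
\]
For an index $g$ they are the set $U_g$ from Subsection~\ref{subs:formula} and
\[
O_g:=\bigcup_{\mu\in T_g}\{\mu\}\times\Omega_{\alpha_\mu}\times\Omega_{\beta_\mu}.
\]
Each object is made of at most two atoms. Let $U$ be the disjoint union of the $U_\gamma$, and $N_\gamma:=|U_\gamma|$. Each slot has a variable $X_{i,p}$ or $Z_{w,u}$ of its own, so
\begin{equation}\label{eq:ranges}
16r\le N_\gamma\le|U|\le n.
\end{equation}

For $I\subseteq U$, a \emph{configuration on $I$} is an injective map $a$ on $I$ with $a(u)\in O_\gamma$ for all $u\in I\cap U_\gamma$. Let $\cC_I$ be the set of these. By an \emph{event on $I$} we mean an invariant function $\cC_U\to\{0,1\}$ whose value at $\pi$ depends only on $\pi|_I$.

Each $\pi\in\cC_U$ determines values for the variables of $\Phi$. We set $X_{i,p}:=\one[\pi(i,p)\in\Omega_{Y_i}]$ and define $P_w,\dots,P_w'''$ by \eqref{eq:andsol}. If $w=(\mu,p,p')$, and if $\alpha_\mu$ and $\beta_\mu$ involve $Y_i$ and $Y_{i'}$, respectively, we set
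\[
Z_{w,u}:=\one\big[\pi(u)=(\mu,\pi(i,p),\pi(i',p'))\big].
\]
Note that $Z_{w,u}=1$ implies $P_w=1$. Since $\pi$ is injective, it follows that at most one literal of each long equation equals $1$. So we can put $S_j:=\ell_1+\dots+\ell_j\in\{0,1\}$ for $j<k$ in \eqref{eq:prefix}.
In this way every function on $\{0,1\}^n$ becomes an invariant function on $\cC_U$.

\begin{lemma}\label{lem:local}
As functions on $\cC_U$,
\begin{enumerate}[\rm(a)]
\item each clause of $\Phi$ is zero or one of $D_w:=P_w-\sum_uZ_{w,u}$ and $D_u:=1-\sum_wZ_{w,u}$;
\item each product of at most $d$ literals is a sum, with signs $\pm1$, of at most $(n+1)^d$ events on sets of at most $r$ slots.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations \eqref{eq:and}, and the equations \eqref{eq:prefix} with $j<k$, hold on $\cC_U$. So their clauses vanish. For $j=k$ the clauses are $S_{k-1}\ell_k=0$ and $(1-S_{k-1})(1-\ell_k)=1-\ell_1-\dots-\ell_k$. This proves (a).

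The variables other than the $S_j$, and their negations, are events on at most three slots. Each $S_j$ is a sum of at most $n$ such events. So each literal is a signed sum of at most $n+1$ of them, and (b) follows by multiplying out.
\end{proof}

\subsection{Formal sums}

We now count configurations as if $\Omega_\alpha$ had
\[
t_\alpha:=N\alpha(y)\ge4r
\]
elements. Let $a$ and $b$ range over finite tuples of configurations with prescribed domains, where $a$ may be the empty tuple. Let $\ph(a,b)$ be an invariant real function. For fixed $a$, the subgroup of $\fG$ that fixes all atoms of $a$ has finitely many orbits on the tuples $b$. Define
\begin{equation}\label{eq:int}
\int\ph(a,b)\,db:=\sum_b\ph(a,b)\prod_{\alpha\in\Lambda}\big(t_\alpha-n_\alpha(a)\big)_{n_\alpha(b\mid a)}.
\end{equation}
Here $b$ runs through representatives of these orbits, $n_\alpha(a)$ is the number of distinct atoms from $\Omega_\alpha$ in $a$, and $n_\alpha(b\mid a)$ is the number of those that occur in $b$ but not in $a$. The result is an invariant function of $a$, and its values are polynomials in $t=(t_\alpha)$.

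Suppose for a moment that the $t_\alpha$ are integers, so large that all atoms of $a$ are among the first $t_\alpha$ atoms of each $\Omega_\alpha$. Then \eqref{eq:int} is the ordinary sum of $\ph(a,b)$ over all $b$ made of these first atoms. Polynomials that agree at all large integer points are equal. Hence \emph{every identity between iterated ordinary sums that holds for all large integer $t$ also holds for the formal sums \eqref{eq:int} at real $t$.} In particular, we may interchange and combine formal sums, pull out factors, and reindex along equivariant bijections.

The formal numbers of elements of the sets $O_\gamma$ are
\[
M_i:=t_{Y_i}+t_{1-Y_i},\qquad M_g:=\sum_{\mu\in T_g}t_{\alpha_\mu}t_{\beta_\mu}.
\]
By the hypothesis of Proposition~\ref{prop:E},
\begin{equation}\label{eq:MN}
M_i=N_i\qquad\text{and}\qquad|M_g-N_g|\le\ep.
\end{equation}
If the configurations in $a$ take exactly $n_\gamma$ distinct values in $O_\gamma$, the principle above gives
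\begin{equation}\label{eq:fresh}
\int_{\cC_J}\one[\,b\text{ takes none of these values}\,]\,db=\prod_{\gamma\in\Gamma}(M_\gamma-n_\gamma)_{|J\cap U_\gamma|}.
\end{equation}
In particular, $m_I:=\int_{\cC_I}1\,db=\prod_\gamma(M_\gamma)_{|I\cap U_\gamma|}$. By \eqref{eq:ranges} and \eqref{eq:MN}, we have $0<m_I\le(n+1)^{|I|}$ for all $I\subseteq U$.

For an invariant function $\psi$ on $\cC_U$, and thus for any function on $\{0,1\}^n$, we define
\[
E(\psi):=\frac1{m_U}\int_{\cC_U}\psi(\pi)\,d\pi.
\]
Then $E(1)=1$. If $\psi(\pi)=\ph(\pi|_I)$, summing first over the slots outside $I$ by \eqref{eq:fresh} gives
\begin{equation}\label{eq:marg}
E(\psi)=\frac1{m_I}\int_{\cC_I}\ph(a)\,da.
\end{equation}
The weights $\prod_\alpha(t_\alpha)_{n_\alpha(b)}$ in a formal sum without parameter $a$ can be negative. However,
\begin{equation}\label{eq:weights}
\text{they are nonnegative if $b$ has at most $2r$ slots in total,}
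\end{equation}
because then $n_\alpha(b)\le4r\le t_\alpha$. It follows that $0\le E(\chi)\le1$ for each event $\chi$ on at most $2r$ slots.

\subsection{The clauses}

Configurations are injective but not surjective. The next lemma says that $E$ hardly notices this.

\begin{lemma}\label{lem:onto}
Let $|I|\le2r$, let $B\subseteq\cC_I$ be invariant, and let $\sigma\colon B\to O_\gamma$ be an equivariant map such that $\sigma(a)$ is made of atoms of $a$. Then
\[
\psi(\pi):=\one\big[\pi|_I\in B\text{ and }\sigma(\pi|_I)\notin\pi(U)\big]
\]
satisfies $|E(\psi)|\le|M_\gamma-N_\gamma|$.
\end{lemma}

\begin{proof}
Let $\chi$ be the event that $\pi|_I\in B$ and $\sigma(\pi|_I)\notin\pi(I)$. For $u\in U_\gamma\setminus I$, let $\chi_u$ be the event that $\pi|_I\in B$ and $\sigma(\pi|_I)=\pi(u)$. Then $\psi=\chi-\sum_u\chi_u$.

Restriction to $I$ is a bijection from the configurations on $I\cup\{u\}$ satisfying $\chi_u$ to the configurations on $I$ satisfying $\chi$. With $j:=|I\cap U_\gamma|$, formula \eqref{eq:marg} therefore gives $E(\chi_u)=E(\chi)/(M_\gamma-j)$. Hence
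\[
E(\psi)=\Big(1-\frac{N_\gamma-j}{M_\gamma-j}\Big)E(\chi)=\frac{M_\gamma-N_\gamma}{M_\gamma-j}\,E(\chi).
\]
It remains to note that $M_\gamma-j\ge1$ and $0\le E(\chi)\le1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:Eclause}]
By Lemma~\ref{lem:local}, it is enough to show $|E(\chi D_w)|\le\ep$ and $E(\chi D_u)=0$ for each event $\chi$ on a set $J$ of at most $r$ slots.

Let $w=(\mu,p,p')$ with $\mu\in T_g$, and let $i,i'$ be as in the definition of $Z_{w,u}$. The function $\chi D_w$ indicates that $\chi=P_w=1$ and that the object $(\mu,\pi(i,p),\pi(i',p'))\in O_g$ is not in $\pi(U)$. Lemma~\ref{lem:onto} with $I=J\cup\{(i,p),(i',p')\}$ gives $|E(\chi D_w)|\le\ep$.

Next let $u\in U_g$ and write $\pi(u)=(\mu,\omega,\omega')$. After splitting $\chi$ into several events on $J\cup\{u\}$, we may assume that $\chi=1$ determines $\mu$. Then $\omega\in O_i$ and $\omega'\in O_{i'}$ for fixed $i,i'\in[\kappa]$. We have $D_u=0$ if both $\omega$ and $\omega'$ are in $\pi(U)$, and $D_u=1$ otherwise. So
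\[
\chi D_u=\chi\cdot\one[\omega\notin\pi(U)]+\sum_{p\in[N]}\chi\cdot\one[\pi(i,p)=\omega]\cdot\one[\omega'\notin\pi(U)].
\]
Lemma~\ref{lem:onto} applies to each summand, with $|I|\le r+2$ and $\gamma\in\{i,i'\}$. For these $\gamma$ we have $M_\gamma=N_\gamma$. Thus $E(\chi D_u)=0$.
\end{proof}

\subsection{Positivity}

The kernel that computes $E(q^2)$ sees only which objects are equal, and not the atoms they are made of. For $\ep=0$ it agrees with the kernel of honest random bijections, so it has a square root of the same kind. We use this square root to write $E(q^2)$ as a short formal sum of squares.

\begin{proof}[Proof of \eqref{eq:Epos}]
Let $\cC$ be the union of the sets $\cC_I$ with $|I|\le r$. A formal sum over $\cC$ means the sum of the formal sums over these sets. By Lemma~\ref{lem:local}(b), there is an invariant function $\ph$ on $\cC$ with
\begin{equation}\label{eq:phi}
q(\pi)=\sum_{|I|\le r}\ph(\pi|_I)\qquad\text{and}\qquad\sum_{|I|\le r}\max_{\cC_I}|\ph|\le(n+1)^d\|q\|_d.
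\end{equation}
Call $a\in\cC_I$ and $b\in\cC_J$ \emph{compatible} if they are the restrictions of a configuration on $I\cup J$. Put
\[
K_M(a,b):=\frac{\one[a\text{ and }b\text{ are compatible}]}{\prod_\gamma(M_\gamma)_{|(I\cup J)\cap U_\gamma|}},
\]
and define $K_N$ in the same way with $N_\gamma$ instead of $M_\gamma$. By \eqref{eq:marg},
\begin{equation}\label{eq:Eq2}
E(q^2)=\int_{\cC\times\cC}\ph(a)\ph(b)K_M(a,b)\,d(a,b).
\end{equation}

\smallskip
\textbf{Claim.} There is a symmetric invariant function $R$ on $\cC\times\cC$ such that
\[
\Big|\int_\cC R(a,c)R(c,b)\,dc-K_M(a,b)\Big|\le\ep(n+1)^{3r}\qquad\text{for all }a,b\in\cC.
\]

\emph{Explanation.}
The \emph{pattern} of a pair $(a,b)$ consists of the two domains and the set $\{(u,u')\mid a(u)=b(u')\}$. It determines $K_M(a,b)$ and $K_N(a,b)$.

Let $\cC'$ be defined like $\cC$, but with each $O_\gamma$ replaced by a finite set $O'_\gamma$ of $N_\gamma$ elements, these sets being disjoint. Since $N_\gamma\ge2r$, the same patterns occur in $\cC'\times\cC'$ as in $\cC\times\cC$. For $a,b\in\cC'$, the number $K_N(a,b)$ is the probability that independent uniformly random bijections $U_\gamma\to O_\gamma'$ extend both $a$ and $b$. Hence $K_N$ is a positive semidefinite matrix indexed by the finite set $\cC'$. Let $R$ be its positive semidefinite square root. From $\sum_cR(a,c)^2=K_N(a,a)\le1$ we get $|R(a,c)|\le1$.

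The matrix $R$ is a polynomial in $K_N$, so it is invariant under all permutations of the sets $O_\gamma'$. These act transitively on the pairs with a given pattern. Thus $R(a,b)$ depends only on the pattern of $(a,b)$, and we define $R$ on $\cC\times\cC$ by the same values.

Now fix $a,b\in\cC$. The \emph{position} of $c\in\cC$ consists of its domain and a label for each slot $u$ in the domain. The label is $c(u)$ if $c(u)\in\im a\cup\im b$, and the word ``new'' otherwise. There are at most $(n(2r+1)+1)^r\le(n+1)^{2r}$ positions. The position $\theta$ of $c$ determines the patterns of $(a,c)$ and $(c,b)$, and hence the number $\rho_\theta:=R(a,c)R(c,b)\in[-1,1]$. Let $n_\gamma:=|(\im a\cup\im b)\cap O_\gamma|$, and let $\theta_\gamma$ be the number of slots of $U_\gamma$ labelled ``new''. By \eqref{eq:fresh},
\[
\int_\cC R(a,c)R(c,b)\,dc=\sum_\theta\rho_\theta\prod_\gamma(M_\gamma-n_\gamma)_{\theta_\gamma}.
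\]
The same count for a pair in $\cC'\times\cC'$ with the pattern of $(a,b)$, together with $R^2=K_N$, gives
\[
K_N(a,b)=\sum_\theta\rho_\theta\prod_\gamma(N_\gamma-n_\gamma)_{\theta_\gamma}.
\]
In these two sums, each product has at most $r$ factors, all in $[1,n+1]$, and corresponding factors differ by at most $\ep$. So the sums differ by at most $\ep r(n+1)^{3r-1}$. Similarly $|K_M-K_N|\le2r\ep$, since for compatible pairs both are products of the reciprocals of at most $2r$ such factors. As $3r\le n$, the claim follows.\eop

\smallskip
Interchanging formal sums and using \eqref{eq:weights}, we find
\[
\int_{\cC\times\cC}\ph(a)\ph(b)\Big(\int_\cC R(a,c)R(c,b)\,dc\Big)d(a,b)
=\int_\cC\Big(\int_\cC R(c,a)\ph(a)\,da\Big)^2dc\ \ge\ 0.
\]
Again by \eqref{eq:weights}, the formal sum over $\cC_I\times\cC_J$ has nonnegative weights, and they add up to $m_Im_J\le(n+1)^{2r}$. By the claim and \eqref{eq:phi}, the left hand side therefore differs from \eqref{eq:Eq2} by at most
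\[
\ep(n+1)^{3r}\cdot(n+1)^{2r}\cdot(n+1)^{2d}\|q\|_d^2=\ep(n+1)^{17d}\|q\|_d^2.
\]
This proves \eqref{eq:Epos} and completes the proof of Proposition~\ref{prop:E}.
\end{proof}

\section{The complexity of combinatorial semidefinite programs}\label{sec:complexity}

\subsection{The Lasserre hierarchy for satisfiability}

We can now prove the first main result.

\begin{theorem}\label{thm:main}
Let $L$ be a linear pencil of bit size $s$, let $\cQ$ be its counting system from Lemma~\ref{lem:pencil}, and let $d\ge3$. The $3$-CNF $\Phi:=\Phi(\cQ,48d)$ has $d^4s^{O(1)}$ variables and can be computed in time polynomial in $s$ and $d$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $L$ is infeasible;
\item $\cE(\cQ,48d)$ has no vector solution;
\item $\Phi$ has a refutation of degree $3$;
\item $\Phi$ has a refutation of degree $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
The size bound is \eqref{eq:size}. Lemmas~\ref{lem:pencil}(b) and~\ref{lem:vector} show that (i) implies (ii). By Lemma~\ref{lem:three}, (ii) implies (iii), and (iii) trivially implies (iv).

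Suppose that $L$ is feasible. By Lemma~\ref{lem:pencil}(a), Proposition~\ref{prop:E} applies with $\ep=0$. Applying $E$ to a refutation \eqref{eq:ref} of degree $d$ would give $-1\ge0$. So (iv) implies (i).
\end{proof}

\begin{corollary}\label{cor:equiv}\mbox{}
\begin{enumerate}[\rm(a)]
\item LMI feasibility reduces to the problem of distinguishing the $3$-CNFs in $n$ variables that have a refutation of degree $3$ from those that have no refutation of degree $n^{1/5}$.
\item For each fixed $d\ge3$, deciding whether a $3$-CNF has a refutation of degree $d$ is polynomial time equivalent to LMI feasibility.
\end{enumerate}
\end{corollary}

\begin{proof}
By (F1), feasibility and infeasibility of LMIs reduce to each other. For (a), take for $d$ a sufficiently large fixed power of $s$ in Theorem~\ref{thm:main}, so that $n\le d^5$. One reduction in (b) is Theorem~\ref{thm:main}. For the other, represent $\sum_jq_j^2$ in \eqref{eq:ref} by a positive semidefinite Gram matrix and compare the coefficients of the multilinear monomials. This gives an LMI of polynomial size.
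\end{proof}

In particular, a polynomial time algorithm for the problem in (a) would solve PosSLP, and compare sums of square roots, in polynomial time.

The next corollary concerns the approximate problem considered in \cite{od}. The \emph{Lasserre bound of degree $d$} for the maximum of a variable $X_0$ subject to a CNF is the infimum of all $c\in\R$ for which $c-X_0$ is congruent to a right hand side of \eqref{eq:ref} with summands of degree at most $d$.

\begin{corollary}\label{cor:value}
Fix $d\ge4$. LMI feasibility reduces to deciding whether the Lasserre bound of degree $d$ for the maximum of $X_0$, subject to a given satisfiable $4$-CNF, is $0$ or $1$.
\end{corollary}

\begin{proof}
Take $\Phi$ from Theorem~\ref{thm:main} and a new variable $X_0$. The $4$-CNF $\{X_0f\mid f\in\Phi\}$ is satisfied whenever $X_0=0$, and $1-X_0\equiv(1-X_0)^2$. So the bound lies in $[0,1]$. If $L$ is infeasible, multiply a refutation of degree $3$ by $X_0$. Its $q_j$ have degree at most $1$, so $-X_0\equiv\sum_j(X_0q_j)^2+\sum_fh_fX_0f$ shows that the bound is $0$. Conversely, if the bound is less than $1$, then setting $X_0=1$ and rescaling gives a refutation of $\Phi$ of degree $d$. Then $L$ is infeasible.
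\end{proof}

\subsection{Stable sets and cuts}

We turn to the two classical semidefinite programs of combinatorial optimization. All graphs are simple and unweighted.
The \emph{Lov\'asz number} $\vartheta(G)$ is the maximum of $\sum_a\|v_a\|^2$ over all unit vectors $v_0$ and all vectors $v_a$, indexed by the vertices, such that $\langle v_a,v_0-v_a\rangle=0$ for all $a$ and $\langle v_a,v_b\rangle=0$ for all edges $ab$ \cite{lo,gls}.
The \emph{Goemans--Williamson bound} $\sdp(G)$ is the maximum of $\frac12\sum_{ab}(1-\langle s_a,s_b\rangle)$ over all unit vectors $s_a$, where the sum runs over the edges \cite{gw}.
Both numbers can be approximated to polynomially many digits in polynomial time.

\begin{theorem}\label{thm:graphs}
Given a graph $G$ and an integer $k$, each of the questions ``$\vartheta(G)\ge k$?'' and ``$\sdp(G)\ge k$?'' is polynomial time equivalent to LMI feasibility.
\end{theorem}

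\begin{proof}
Both questions are LMI feasibility problems for a Gram matrix. Conversely, let a pencil $L$ be given. Let $\cE:=\cE(\cQ,144)$ be the system of Theorem~\ref{thm:main} for $d=3$, and let $k$ be its number of equations.

\smallskip
\emph{The Lov\'asz number.} We use the conflict graph of \cite{fglss}. For each equation $e$ and each Boolean assignment to the variables of $e$ that satisfies $e$, the graph $G$ has a vertex. Two vertices are adjacent if their assignments disagree on some variable. We claim that $\vartheta(G)\ge k$ if and only if $L$ is feasible.

Let $L$ be feasible, and take $E$ from Proposition~\ref{prop:E} with $\ep=0$. Then $E(ff')$ is a positive semidefinite bilinear form on the polynomials of degree at most $3$. In a Gram representation, let $v_0$ correspond to $1$, and $v_a$ to the indicator function $\chi_a$ of the assignment $a$. These vectors are admissible, and $\|v_a\|^2=E(\chi_a)$. The indicator of an assignment violating $e$ is a multiple of a clause, so $E$ vanishes on it. Hence the vertices of each equation contribute $1$, and $\vartheta(G)\ge k$.

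Now let $\vartheta(G)\ge k$ and take optimal vectors. The vertices $a$ of one equation form a clique, so for them $\sum_a\|v_a\|^2=1-\|v_0-\sum_av_a\|^2$. Thus $\sum_av_a=v_0$ for each equation. For a variable $X$ of $e$, let $v_e(X)$ be the sum of those $v_a$ in this clique for which $a$ sets $X$ to $1$. Then $v_e(X)$ is orthogonal to $v_0-v_{e'}(X)$ for any equations $e,e'$ containing $X$, equal or not. It follows that $\|v_e(X)-v_{e'}(X)\|^2=0$. So $v(1):=v_0$ and $v(X):=v_e(X)$ define a vector solution, and $L$ is feasible by Theorem~\ref{thm:main}.

\smallskip
\emph{The Goemans--Williamson bound.} For each equation take a complete graph on four vertices, labelled $\ell_1,\ell_2,\ell_3,1$. Add one \emph{extra} vertex with label $\ell$ for each $\ell$ that is a literal, $0$ or $1$. Join every vertex with label $\ell$, extra or not, to the extra vertex with label $1-\ell$. Let $j$ be the number of these last edges, and call the graph $H(\cE)$.

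Each complete graph contributes $4-\frac14\|\sum_as_a\|^2$ to the objective, and each other edge contributes at most $1$. Hence $\sdp(H(\cE))\le4k+j$. Equality holds if and only if there are unit vectors $s(\ell)$, depending only on the label, with $s(1-\ell)=-s(\ell)$ and
\[
s(\ell_1)+s(\ell_2)+s(\ell_3)+s(1)=0
\]
for all equations. Through $s(\ell)=v(1-2\ell)$, such families correspond exactly to vector solutions. So $\sdp(H(\cE))\ge4k+j$ if and only if $L$ is feasible.
\end{proof}

\section{The bit size of refutations}\label{sec:size}

\subsection{An exponential lower bound}

Let $\cQ_k$ be the counting system that Lemma~\ref{lem:convert} produces from \eqref{eq:chain} and the additional equation $W_k=0$. Repeated squaring plays the same role in \cite{od,rw,ha}.

The system $\cQ_k$ has no pseudo-solution. By Lemmas~\ref{lem:vector} and~\ref{lem:three}, $\Phi(\cQ_k,N)$ has a refutation of degree $3$. By \eqref{eq:size}, it has $O(kN^4)$ variables and clauses. On the other hand, the point $W_j=2^{-2^j}$ violates only the last equation. So Proposition~\ref{prop:E} applies with
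\begin{equation}\label{eq:eps}
\ep=N^22^{-2^k}
\end{equation}
whenever this is at most $\frac12$. This forces large coefficients in all refutations of degree $N/48$. To cover all degrees, we use the standard method of substituting parities and restricting at random, cf.~\cite{bs}.

\begin{theorem}\label{thm:bits}
For each $d\in\N$ there is a $6$-CNF $\Psi_d$ with $O(d^5)$ variables and clauses, computable in time polynomial in $d$, which has a refutation of degree $6$.
If $d$ is sufficiently large, then in every refutation \eqref{eq:ref} of $\Psi_d$, of any degree, and in every way of writing the $q_j$ and $h_f$ as sums of terms, there are at least $(4/3)^d$ terms in total or there is a coefficient of absolute value greater than $2^{2^d}$.
\end{theorem}

\begin{proof}
Let $\Phi:=\Phi(\cQ_{d+2},48d)$, with $n=O(d^5)$ variables. For each variable $X$ take two new variables $X',X''$, and replace the literals $X$ and $1-X$ by
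\begin{equation}\label{eq:xor}
X'(1-X'')+(1-X')X''\qquad\text{and}\qquad X'X''+(1-X')(1-X''),
\end{equation}
respectively. These two polynomials add up to $1$. Each clause of $\Phi$ becomes a sum of at most eight products of at most six literals. Let $\Psi_d$ be the set of all these products. The substitution turns a refutation of $\Phi$ of degree $3$ into a refutation of $\Psi_d$ of degree $6$.

Suppose that a refutation of $\Psi_d$ has fewer than $(4/3)^d$ terms, all with coefficients of absolute value at most $2^{2^d}$. Independently for each $X$, choose one of $X',X''$ at random and set it to a random bit. Replace the other one by $X$ if the bit is $0$, and by $1-X$ if it is $1$.
In each of the two sums \eqref{eq:xor}, one summand becomes zero and the other becomes the original literal. So each clause of $\Psi_d$ becomes zero or a clause of $\Phi$, and we obtain a refutation of $\Phi$.

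A given literal becomes zero with probability $\frac14$. Thus a term involving more than $d$ of the pairs $\{X',X''\}$ survives with probability at most $(3/4)^d$. By the union bound, some choice removes all such terms. Each remaining term is congruent to a term with at most $d$ literals and no larger coefficient. Up to $\equiv$, the polynomials in the resulting refutation of $\Phi$ therefore have degree at most $d$, and they satisfy
\[
\sum_j\|q_j\|_d+\sum_f\|h_f\|_d\le B:=(4/3)^d\,2^{2^d}.
\]
For large $d$ we can apply the form $E$ of Proposition~\ref{prop:E}, with $\ep$ as in \eqref{eq:eps}. This yields
\[
1\le\ep(n+1)^{17d}B^2=(48d)^2(n+1)^{17d}(4/3)^{2d}\,2^{-2^{d+1}}.
\]
The right hand side tends to $0$ as $d\to\infty$, a contradiction.
\end{proof}

\begin{corollary}
There are $6$-CNFs in $n$ variables, for infinitely many $n$, which have a refutation of degree $6$, while every refutation with rational coefficients written in binary takes $2^{\Omega(n^{1/5})}$ bits. In particular, no algorithm outputs such a refutation in time $n^{O(d)}$ for every $6$-CNF that has a refutation of degree $d$.\qed
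\end{corollary}

It makes no difference if the squares carry nonnegative weights, or if their sum is given by a Gram matrix. Indeed, taking the square root of a Gram matrix with at most $b$ rows and entries bounded by $2^b$ gives at most $b^2$ terms with real coefficients bounded by $2^{b/2}$, and Theorem~\ref{thm:bits} allows real coefficients.

\subsection{Examples and concluding remarks}

\begin{example}
The single equation $Y\cdot Y+Y\cdot Y=1$ is a counting system. Its formula says that there are a set $S\subseteq[N]$ and a bijection from two copies of $S\times S$ onto a set of $N^2$ elements. It is unsatisfiable because $\sqrt2$ is irrational. But $1/\sqrt2\in[\frac14,\frac34]$, so for $N=48d$ it has no refutation of degree $d$.
\end{example}

\begin{example}
There is a constant $c>0$ such that for infinitely many $m$, some graph on $m$ vertices has a Goemans--Williamson bound which is not an integer but lies within $2^{-2^{cm}}$ of one. So the second question in Theorem~\ref{thm:graphs} cannot be answered by computing polynomially many digits and rounding.

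To see this, let $H:=H(\cE(\cQ_k,48))$ be the graph from the proof of that theorem, with $k$ large. It has $m=\Theta(k)$ vertices. Let $b=O(k)$ be the integer upper bound for $\sdp(H)$ found there. Since there is no vector solution, $\sdp(H)<b$.

Take $E$ from Proposition~\ref{prop:E} with $d=1$ and $\ep$ as in \eqref{eq:eps}, and put $\eta:=\ep(n+1)^{17}$. Let $\ell_a$ be the label of the vertex $a$. The matrix $A$ with entries $E((1-2\ell_a)(1-2\ell_{a'}))$ has unit diagonal, and $A\succeq-4m\eta I$ by \eqref{eq:Epos}. The objective takes the value $b-\sum_eE(e^2)$ at $A$, which is at least $b-O(k\eta)$ by \eqref{eq:esq} and \eqref{eq:Eclause}. The matrix $(A+4m\eta I)/(1+4m\eta)$ is a Gram matrix of unit vectors, and it shows that
\[
0<b-\sdp(H)\le k^{O(1)}2^{-2^k}.
\]
\end{example}

Theorem~\ref{thm:bits} is about coefficients written in binary. One may hope for a more compact format, for instance one based on iterated real radicals as in \cite{ks}. Theorem~\ref{thm:main} says what this would take. Suppose that, in some format, every $3$-CNF with a refutation of degree $3$ had a certificate of polynomial length which could be checked in polynomial time, and which guaranteed a refutation of degree $n^{1/5}$. Then LMI feasibility would lie in $\mathrm{NP}\cap\text{co-NP}$, by Corollary~\ref{cor:equiv} and (F1). Conversely, if LMI feasibility lies in NP, such a format exists. Thus infeasible LMIs have short certificates in the bit model if and only if this one family of Boolean relaxations does. Whether they do remains open.

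\end{document}
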